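\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\mathbf{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{On the homology of unitary groups\\ with arbitrary algebraic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

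\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

\paragraph*{Main results}
Djament \cite{Dj} determined the stable homology of the hyperbolic unitary groups over any ring, with coefficients in a polynomial functor, in terms of functor homology and of homology with constant coefficients. This extended work of Scorichenko \cite{Sc} on general linear groups and of Djament and Vespa \cite{DV} on finite fields. To draw a conclusion about a single group one also needs a twisted stability theorem, and those of \cite{Dw,vdK,RWW} require the rank to be large compared with the degree of the functor. For a fixed group, this reaches only finitely many irreducible representations.

Much more is known for arithmetic groups. By Borel's vanishing theorem \cite{Bo1,Bo2}, their cohomology with coefficients in a non-trivial irreducible algebraic representation is zero in a range of degrees that does \emph{not depend on the representation}. The proof is analytic, and does not apply to groups such as $GL_n(\Z[x])$ or the discrete group $Sp_{2n}(\mathbb{C})$. We prove a theorem of this kind over every ring of finite stable rank, and use it to compute the homology with all irreducible algebraic coefficients in a linear range.

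Let $\Gamma_n$ be either $GL_n(A)$, for a ring $A$ of finite stable rank $\rho$, or the hyperbolic unitary group $U_{n,n}(R)$ of a ring with anti-involution of finite unitary stable rank $\rho$. The second case includes $Sp_{2n}$ and $O_{n,n}$. Let $K$ be an algebraically closed field of characteristic zero. Choose a homomorphism from the ring to a finite-dimensional semisimple $K$-algebra, whose image spans that algebra and which respects involutions in the unitary case. For a commutative ring with trivial involution, this is a finite set of homomorphisms to $K$. We obtain a map $\Gamma_n\to\G_n$, where $\G_n$ is a product of general linear, orthogonal and symplectic groups over $K$.

Let $E$ be the sum of the standard representations of the factors of $\G_n$, together with the duals for the general linear factors. The \emph{degree} of an irreducible algebraic representation $V$ of $\G_n$ is the least $k$ such that $V\otimes\chi$ occurs in $E^{\otimes k}$ for some character $\chi$.

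\begin{thi}\label{t1}
If $n\geq 4d+\rho+5$, then $H_d(\Gamma_n;V)=0$ for every irreducible algebraic representation $V$ of $\G_n$ of degree greater than $2d$.
\end{thi}

So in this range all the homology is carried by representations that come from polynomial functors of degree at most $2d$, up to a character. The bound $2d$ is attained (Example~\ref{exsharp}).

Every irreducible representation is of the form $V_\lambda(n)\otimes\chi$, where $\lambda$ is a family of partitions, \emph{admissible} in the sense of \S\,\ref{ssirr}, and $V_\lambda(n)$ is the corresponding space of traceless tensors. In Section~\ref{sval} we attach to $\lambda$ an explicit graded vector space $M_\lambda$. It is built from positive-degree Tor groups over the ring, and is zero when $|\lambda|$ is odd.

\begin{thi}\label{t2}
Let $n\geq 4d+\rho+5$ and let $\lambda$ be admissible in rank $n$. If $\chi$ is trivial on $\Gamma_\infty$, then
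$$H_d(\Gamma_n;V_\lambda(n)\otimes\chi)\simeq\bigoplus_{p+q=d}H_p(\Gamma_\infty;K)\otimes (M_\lambda)_q .$$
Otherwise this homology group is zero.
\end{thi}

Here is a concrete case. Write $V_{\alpha,\beta}$ for the irreducible representation of $GL_n(K)$ whose highest weight has the parts of $\alpha$ as its positive entries and the negatives of the parts of $\beta$ as its negative entries. Write $[\alpha]$ for the Specht module.

\begin{thi}\label{t3}
Let $A$ be a field of characteristic zero or a ring $\Z[x_1,\dots,x_t]$, with a homomorphism to $K$. Put $\Omega^+=\bigoplus_{i>0}\Omega^i_{A/\Z}\otimes_AK$, graded by $i$. Let $\alpha$ and $\beta$ be partitions with at most $n/2$ rows each. In degrees $d\leq (n-\rho-5)/4$, the homology $H_*(GL_n(A);V_{\alpha,\beta})$ is zero if $|\alpha|\neq|\beta|$. If $|\alpha|=|\beta|=j$, it is
$$H_*(GL_\infty(A);K)\otimes\Hom_{\Sy_j}\big([\alpha]\otimes[\beta],(\Omega^+)^{\otimes j}\big),$$
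where $\Sy_j$ permutes the tensor factors with Koszul signs.
\end{thi}

We also obtain a purely algebraic proof of Borel's vanishing for these groups.

\begin{thi}\label{t4}
Suppose that the ring, tensored with $\mathbb{Q}$, is a finite-dimensional semisimple algebra. If $n\geq 4d+\rho+5$, then $H_d(\Gamma_n;V)=0$ for every irreducible algebraic representation $V$ of dimension greater than one.
\end{thi}

The closest earlier result is the uniform twisted stability theorem of Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}. It gives ranges independent of the representation for mapping class groups, automorphism groups of free groups and braid groups. It takes Borel's theorem for an arithmetic quotient as an input, whereas we prove a statement of Borel's type with no arithmetic hypothesis.

For arithmetic groups, analytic methods give better ranges than ours \cite{LS}, and we do not claim that the constant $4$ is optimal. We do not treat the anisotropic groups $O_n$ of \cite[\S\,6]{Dj}. As in that paper, the homology with constant coefficients is not computed.

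\paragraph*{Methods}
We prove Theorem~\ref{t1} for coefficients $F\otimes V$, where $F$ is a tensor product of $r$ additive functors, by induction on $2d+r$. We show that the map from the homology of $\Gamma_{n-1}$ to that of $\Gamma_n$ is both surjective and zero.

Surjectivity comes from the usual spectral sequence of the complex of frames. Its rows do not vanish. However, once they are filtered using the branching rule, the induction hypothesis makes them contractible. The use of branching rules in this context is due to \cite{MPPR}.

To see that the map is zero, we factor it through a semidirect product $\Gamma_{n-1}\ltimes N$ with $N$ unipotent, and replace $V$ by a truncated generalized Verma module. The homology of $N$ with coefficients in this module is an exterior algebra on the kernel of the map from $N$ to $\G_n$. This exchanges the size of $V$ for homological degree, and the kernel is what forces the extra factor $F$ into the induction. The step is modelled on the use of affine groups by Suslin \cite{Su} and Djament \cite{Dj2} to study congruence subgroups. Separating homology by the weights of a dilation is also classical, see for instance \cite{NS}.

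\paragraph*{Organization}
Section~\ref{sfr} sets up the spectral sequence. Section~\ref{srep} contains the representation theory, and Section~\ref{spar} the vanishing criterion. Section~\ref{smain} proves Theorem~\ref{t1}. Section~\ref{sval} computes the stable values from \cite{Dj} and proves the other theorems. The appendix recalls two facts about functor homology.

\paragraph*{Notation and conventions}
\begin{enumerate}
\item Unadorned tensor products of vector spaces are over $K$. We put $X_K=X\otimes_\Z K$ for an abelian group or a ring $X$.
\item $\PP(R)$ is the category of finitely generated projective right $R$-modules.
\item $\Sch_\lambda$ and $\Sch_{\lambda/\mu}$ are the Schur and skew Schur functors.
\item All homology of groups is that of discrete groups. Representations of $\G_n$ are algebraic and finite-dimensional, hence semisimple.
\end{enumerate}

\section{A framework for homological stability}\label{sfr}

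\subsection{Groups and frames}
We use the hermitian formalism of \cite[\S\S\,4 and 5.2]{Dj} in one of two situations.
\begin{itemize}
\item[(U)] $R$ is a ring with anti-involution and $\epsilon=\pm1$. The functor $T$ on $\PP(R)$ is that of $\epsilon$-quadratic forms or that of even $\epsilon$-hermitian forms. $H$ is the hyperbolic plane.
\item[(L)] $R=A\times A^{op}$ with the exchange involution, $T$ is the functor of hermitian forms, and $H=R$ with the form $\bar xy$.
\end{itemize}
Let $\Q$ be the category of modules in $\PP(R)$ equipped with a possibly degenerate form. Let $H^n$ be the orthogonal sum of $n$ copies of $H$, and $\Gamma_n$ its automorphism group. Thus $\Gamma_n=U_{n,n}(R)$ in case (U) and $\Gamma_n=GL_n(A)$ in case (L). The subgroup $\Gamma_{n-p}$ acts on the first $n-p$ summands, and $\Gamma_\infty=\bigcup_n\Gamma_n$. We put
$$s=\rho+2\geq3 .$$

A \emph{$p$-frame} in $P\in\Q$ is a morphism $\sigma:H^p\to P$, that is, a sequence of $p$ orthogonal copies of $H$. Its orthogonal complement is denoted $\sigma^\perp$, and $d_i\sigma$ is obtained by omitting the $i$-th copy. The $p$-frames, for $p\geq0$, form a basis of a complex with differential $\sum(-1)^{i-1}d_i$.

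\begin{thm}[{\cite{vdK,Ch,MvdK}, see \cite[\S\S\,5.3--5.4]{RWW}}]\label{conn}
If $n\geq p+s$, then $\Gamma_n$ acts transitively on the $p$-frames in $H^n$. If $n\geq 2p+s$, the complex of frames in $H^n$ is exact in degree $p$.
\end{thm}

\subsection{Tensor functors}
\begin{defi}
A \emph{pure tensor functor of degree $r$} is a functor on $\PP(R)$ of the form $P\mapsto\bigotimes_{i=1}^r(P\otimes_RM_i)$, where the $M_i$ are left $R_K$-modules of any dimension. A \emph{tensor functor of degree $\leq r$} is a direct summand of a direct sum of pure tensor functors of degrees $\leq r$. We write $F_n=F(H^n)$.
\end{defi}

If $F$ is a tensor functor of degree $\leq r$, then $\Delta F(P)=\ker(F(P\oplus H)\to F(P))$ is a tensor functor of degree $\leq r-1$. It is zero if $r=0$.

Put $C_p(P;F)=\bigoplus_\sigma F(\sigma^\perp)$, the sum being over the $p$-frames in $P$. The inclusions $\sigma^\perp\subset(d_i\sigma)^\perp$ make this a complex. Antisymmetrization over the reorderings of a frame is an idempotent chain map. Its image $C^{alt}_\bullet(P;F)$ is the complex of oriented, unordered frames. The next lemma is a version of a result of \cite{MPP}.

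\begin{lm}\label{exact}
If $F$ is a tensor functor of degree $\leq r$, then $C^{alt}_\bullet(H^n;F)$ is exact in degree $p$ for $n\geq 2p+r+s$.
\end{lm}

\begin{proof}
For $r=0$ this follows from Theorem~\ref{conn}. We argue by induction on $r$. The complex $Y_\bullet=C^{alt}_\bullet(H^n;K)\otimes F_n$ is exact in degree $p$. For each frame $\sigma$, the cross-effect decomposition gives
$$F_n=\bigoplus_{\sigma'\subset\sigma}(\Delta^{|\sigma'|}F)(\sigma^\perp),$$
where $\sigma'$ runs over the subframes of $\sigma$. Omitting a member of $\sigma$ maps the summand indexed by $\sigma'$ into the summand indexed by $\sigma'$ with that member removed, if it was there. So the conditions $|\sigma'|\leq j$ define a filtration of $Y_\bullet$ by subcomplexes.

The bottom step is $C^{alt}_\bullet(H^n;F)$. The $j$-th quotient is the sum, over the unordered $j$-frames $\sigma'$, of the complexes $C^{alt}_{\bullet-j}(\sigma'^\perp;\Delta^jF)$. For $1\leq j\leq\min(r,p+1)$ we have
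$$n-j\geq 2(p+1-j)+(r-j)+s .$$
Hence $\sigma'^\perp\simeq H^{n-j}$, and by induction the $j$-th quotient is exact in degree $p+1$. For larger $j$ it is zero in that degree. The long exact sequence gives the result.
\end{proof}

\subsection{The spectral sequence}\label{ssss}
Let $V$ be a $K[\Gamma_n]$-module. The hyperhomology of $\Gamma_n$ with coefficients in $C^{alt}_\bullet(H^n;F)\otimes V$ gives a spectral sequence $E^1_{p,q}$, with $p,q\geq0$. By Lemma~\ref{exact}, its abutment vanishes in total degrees at most $(n-r-s)/2$.

Each row $(E^1_{\bullet,q},d^1)$ is a direct summand of the row $\tilde E^1_{\bullet,q}$ obtained from $C_\bullet(H^n;F)$. The two rows agree in columns $0$ and $1$. For $p\leq n-s$, Shapiro's lemma gives
\begin{equation}\label{E1}
\tilde E^1_{p,q}=H_q(\Gamma_{n-p};F_{n-p}\otimes V).
\end{equation}

To describe the faces, let $w_i$ be the following signed permutation of the last $p$ summands of $H^n$. It moves the $i$-th of them to position $n-p+1$, with a sign chosen so that the determinant is $1$, and keeps the others in order. It centralizes $\Gamma_{n-p}$ and acts trivially on $F_{n-p}$. The face $d_i$ is induced by the inclusions $\Gamma_{n-p}\subset\Gamma_{n-p+1}$ and $F_{n-p}\subset F_{n-p+1}$, and by the action of $w_i$ on $V$.

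Every character of $\Gamma_\infty$ is trivial on the $w_i$, because they lie in the image of the perfect group $SL_n(\Z)$. Quillen's argument now gives classical twisted stability, in the form that we need.

\begin{pr}\label{stab}
Let $F$ be a tensor functor of degree $\leq r$ and $\chi$ a character of $\Gamma_\infty$. The map $H_q(\Gamma_{n-1};F_{n-1}\otimes\chi)\to H_q(\Gamma_n;F_n\otimes\chi)$ is bijective for $n\geq 2q+r+s+3$.
\end{pr}

\begin{proof}
We use induction on $q$, and take $V=\chi$ in the spectral sequence. All faces equal the stabilization map. So the differential of $\tilde E^1$ leaving column $p$ is stabilization for odd $p$, and zero for even $p$.

Let $k\geq2$. Row $q-k+1$ is exact in columns $k$ and $k+1$ if stabilization is bijective in degree $q-k+1$ for targets of rank at least $n-2$ (when $k=2$), or at least $n-k-1$ (when $k\geq3$). The induction hypothesis covers these ranks. So no higher differential reaches the positions $(0,q)$ and $(1,q)$. The abutment vanishes in total degrees at most $q+1$, hence $E^2_{0,q}=E^2_{1,q}=0$. Since the differential leaving column $2$ is zero, the result follows.
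\end{proof}

\section{Tools from representation theory}\label{srep}

\subsection{Irreducible representations}\label{ssirr}
Fix a finite-dimensional semisimple $K$-algebra $D$ with a $K$-linear anti-involution, and a surjection $R_K\to D$ respecting the involutions. Let $(S_j)_{j\in J}$ be the simple left $D$-modules, and let $S$ be their sum. The involution and duality induce an involution $j\mapsto j^*$ of $J$. Put
$$E_j(P)=P\otimes_RS_j,\qquad E(P)=P\otimes_RS,\qquad \delta_j=\dim E_j(H).$$
Let $\G_n$ be the unitary group of $H^n\otimes_RD$. By Morita theory it has one factor $O(E_j(H^n))$ or $Sp(E_j(H^n))$ for each $j=j^*$. It has one factor $GL(E_j(H^n))$ for each pair $j\neq j^*$, and then $E_{j^*}(H^n)$ is dual to $E_j(H^n)$. Its characters are products of powers of determinants, so they make sense for all $n$ at once.

Let $\bar S$ be $S$ regarded as a right module through the involution. The form on $P\in\Q$ defines a natural contraction
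\begin{equation}\label{contr}
c:E(P)\otimes E(P)\to\bar S\otimes_{R_K}S,\qquad (x\otimes u)\otimes(y\otimes v)\mapsto u\otimes\langle x,y\rangle v .
\end{equation}
Its components are the invariant pairings between $E_{j^*}$ and $E_j$. Let $E^{[k]}(P)\subset E(P)^{\otimes k}$ be the common kernel of the contractions $c_{ab}$ of all pairs of factors.

Let $\lambda=(\lambda^j)_{j\in J}$ be a family of partitions of total size $|\lambda|=k$. The functor $\Sch_\lambda(P)=\bigotimes_j\Sch_{\lambda^j}(E_j(P))$ is the image of an idempotent $e_\lambda$ of $E^{\otimes k}$, made of projections onto the $E_j$ and Young symmetrizers. We put
$$V_\lambda(n)=e_\lambda E^{[k]}(H^n)\subset\Sch_\lambda(H^n),$$
so that $V_\lambda(n-1)\subset V_\lambda(n)$. We call $\lambda$ \emph{admissible in rank $n$} if each $\lambda^j$ has at most $n\delta_j/2$ rows.

We recall Weyl's construction (see \cite[Ch.~10]{GW}, and \cite{Ko} for mixed tensors). If $\lambda$ is admissible, $V_\lambda(n)$ is irreducible.
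\begin{itemize}
\item On a factor with $j=j^*$, its highest weight is $\lambda^j$. For an orthogonal factor, the restriction to $SO$ may have a second constituent, with the last entry negated.
\item On a general linear factor, the positive entries of the highest weight are given by $\lambda^j$, and the negative entries by $\lambda^{j^*}$.
\end{itemize}
Every irreducible representation is $V_\lambda(n)\otimes\chi$ with $\lambda$ admissible: in each general linear factor, twist so that $0$ is a median of the entries. The degree of an irreducible representation is the sum of the absolute values of the entries of its highest weight, minimized over twists by characters. For admissible $\lambda$, the degree of $V_\lambda(n)\otimes\chi$ is therefore $|\lambda|$.

By semisimplicity, the kernel and the image of the map $(c_{ab})$ on $E(H^n)^{\otimes k}$ are direct summands. So for any $K[\Gamma_n]$-module $W$,
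\begin{equation}\label{kernel}
H_q(\Gamma_n;W\otimes V_\lambda(n))=e_\lambda\cdot\bigcap_{a<b}\ker\big(c_{ab}\text{ on }H_q(\Gamma_n;W\otimes E(H^n)^{\otimes k})\big).
\end{equation}
This is compatible with stabilization. Applying Proposition~\ref{stab} to the sources and targets of the $c_{ab}$ gives the following.

\begin{cor}\label{stab2}
If $F$ is a tensor functor of degree $\leq r$ and $n\geq 2q+r+|\lambda|+s+3$, the map
$$H_q(\Gamma_{n-1};F_{n-1}\otimes V_\lambda(n-1)\otimes\chi)\to H_q(\Gamma_n;F_n\otimes V_\lambda(n)\otimes\chi)$$
is bijective.
\end{cor}

\subsection{Restriction to $\G_{n-p}$}
\begin{lm}\label{rows}
Let $V$ be an irreducible representation of $\G_n$, and let $n\geq 2m_0+3p_0$. Suppose that for some $p\leq p_0$ the restriction of $V$ to $\G_{n-p}$ has a constituent of degree at most $m_0$. Then $V\simeq V_\lambda(n)\otimes\chi$ with $\lambda$ admissible in rank $n-p_0$.
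\end{lm}

\begin{proof}
After twisting by a character, the highest weight of the constituent has at most $m_0$ non-zero entries. By the interlacing rules \cite[Ch.~8]{GW}, lowering the dimension of a standard representation by $p\delta_j$ lowers the number of positive entries by at most $p\delta_j$. The same holds for the negative entries in a general linear factor. So each $\lambda^j$ has at most $m_0+p_0\delta_j\leq(n-p_0)\delta_j/2$ rows.
\end{proof}

Write $H^n=H^{n-p}\oplus H^p$. Then
$$\Sch_\lambda(H^n)=\bigoplus_{\mu\subset\lambda}\Sch_\mu(H^{n-p})\otimes\Sch_{\lambda/\mu}(H^p).$$
Let $\Phi^p_i\subset V_\lambda(n)$ consist of the elements whose degree in $H^p$ is at most $i$. This is an increasing filtration by $\G_{n-p}$-submodules.

\begin{lm}\label{filt}
Let $\lambda$ be admissible in rank $n-p$. Taking leading terms gives an isomorphism
$$\Phi^p_i/\Phi^p_{i-1}\simeq\bigoplus_{|\mu|=|\lambda|-i}V_\mu(n-p)\otimes\Sch_{\lambda/\mu}(H^p).$$
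For $1\leq l\leq p$, the element $w_l$ maps $\Phi^p_i$ into $\Phi^{p-1}_i$. On the quotients it induces the tensor product of the inclusion $V_\mu(n-p)\subset V_\mu(n-p+1)$ with the map given by the projection $H^p\to H^{p-1}$ that omits the $l$-th summand.
\end{lm}

\begin{proof}
Each contraction is the sum of the contraction over $H^{n-p}$, which preserves the degree in $H^p$, and the contraction over $H^p$, which lowers that degree by two. So the leading term of a traceless tensor is traceless with respect to $H^{n-p}$. This gives an injection from the left side to the right side.

All $\mu\subset\lambda$ are admissible in rank $n-p$, so the stable branching rule \cite{KT,Ko} gives
$$\dim V_\lambda(n)=\sum_\mu\dim V_\mu(n-p)\cdot\dim\Sch_{\lambda/\mu}(H^p).$$
Hence all these injections are bijective.

The element $w_l$ moves the $l$-th summand of $H^p$ out of the last $p-1$ positions. It therefore lowers the degree of the terms that involve this summand. On the other terms it only reindexes the remaining summands, in order.
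\end{proof}

\subsection{The grading by a cocharacter}\label{ssgr}
We define $\tau(t)\in\operatorname{Aut}(H^n\otimes\mathbb{Q})$, acting only on the last summand. In case (U), let $(e,f)$ be the hyperbolic basis of that summand, and put $\tau(t)e=te$ and $\tau(t)f=t^{-1}f$. In case (L), put $\tau(t)=\operatorname{diag}(1,\dots,1,t)$.

This gives a cocharacter of $\G_n$ commuting with $\G_{n-1}$. The positive-weight part of the Lie algebra of $\G_n$ is $\n=\n_1\oplus\n_2$, where $\n_2=0$ in case (L). Let $\n^-$ be the negative-weight part. We grade $V=V_\lambda(n)\otimes\chi$ by the weights of $\tau$ on $V_\lambda(n)$.

\begin{lm}\label{wts}
Let $n\geq3$, and let $\lambda$ be admissible in rank $n$ with $k=|\lambda|\geq1$. Let $-h$ and $h'$ be the lowest and highest weights of $V$. Then $h,h'\geq0$ and $h+h'\geq1$. Moreover $V=U(\n)V_{-h}$, and every $\G_{n-1}$-constituent of $V_{-h}$ has degree at least $\min(k-h,\,n/2-1)$. The same holds with $\n^-$, $V_{h'}$ and $h'$.
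\end{lm}

\begin{proof}
An irreducible representation of the identity component of $\G_n$ is generated under $\n$ by its lowest $\tau$-weight space, and this space is irreducible under the centralizer of $\tau$. Put $r_j=\dim S_j$. The highest weight of $\G_{n-1}$ on that space is obtained from the highest weight of $V$ by deleting, in the factor $j$:
\begin{itemize}
\item the first $r_j$ entries, for an orthogonal or symplectic factor;
\item the first $r_j$ and the last $r_j$ entries, for a general linear factor in case (U);
\item the last $r_j$ entries in case (L), or the first $r_j$ entries if one considers $V_{h'}$.
\end{itemize}
By admissibility, $h$ is the sum of the absolute values of the deleted entries, and likewise for $h'$. Some extreme entry is non-zero, so $h+h'\geq1$.

The absolute values of the remaining entries have sum $k-h$. The degree can be smaller than this only if a non-zero constant is subtracted from the entries in some general linear factor. In that factor, at least $n\delta_j/2-\delta_j$ of the remaining entries are $\geq0$, and at least as many are $\leq0$. After the subtraction, the absolute values therefore have sum at least $n/2-1$.
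\end{proof}

\section{A vanishing criterion}\label{spar}

\subsection{A unipotent subgroup and its dilation}
In case (U), take the form antilinear in its first variable, with $\langle e,f\rangle=1$. Let $N\subset\Gamma_n$ be the group of automorphisms
$$g_{x,a}:\quad e\mapsto e,\qquad y\mapsto y-\epsilon e\langle x,y\rangle\quad(y\in H^{n-1}),\qquad f\mapsto f+x+ea,$$
where $x\in H^{n-1}$ and $a\in R$ are such that the form vanishes on $f+x+ea$. Every $x$ occurs, and $g_{x,a}g_{x',a'}=g_{x+x',\,a+a'-\epsilon\langle x,x'\rangle}$. The subgroup $Z=\{g_{0,a}\}$ is centralized by $N$ and by $\Gamma_{n-1}$, and $Z_K=\{a\in R_K:\bar a+\epsilon a=0\}$. The quotient $X=N/Z$ is $H^{n-1}$.

In case (L), let $N$ be the group of matrices that differ from the identity only in the off-diagonal entries of the last row. Put $Z=0$ and $X=N$.

In both cases $N$ maps into $\exp\n$. Since $R_K\to D$ is surjective, there are exact sequences of $\Gamma_{n-1}$-modules
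$$0\to I_1\to X_K\to\n_1\to0,\qquad 0\to I_2\to Z_K\to\n_2\to0 .$$
The action on $I_2$ is trivial. The module $I_1$ is $H^{n-1}\otimes_RM$, where $M$ is the kernel of $R_K\to D$ in case (U), and one of its two components in case (L). So $\Lambda^aI_1$ is the value on $H^{n-1}$ of a tensor functor of degree $\leq a$.

Put $B=\Gamma_{n-1}\ltimes N$. Let $\theta$ be the endomorphism of $B$ that is the identity on $\Gamma_{n-1}$ and sends $g_{x,a}$ to $g_{2x,4a}$. In case (L) it is multiplication by $2$ on $N$. Rationally, $\theta$ is conjugation by $\tau(2)$.

Consider $K[B]$-modules $W$ on which $N$ acts nilpotently, equipped with a linear map $\theta_W$ such that $\theta_W(gx)=\theta(g)\theta_W(x)$. We require $\theta_W$ to be killed by a polynomial whose roots are integer powers of $2$. The \emph{part of weight $u$} is the generalized eigenspace for $2^u$.

The pair $(\theta,\theta_W)$ acts on the homology of $B$, $N$ and $Z$ with coefficients in $W$, and on the Hochschild--Serre spectral sequences. The same applies to $B/Z$ and $X$ when $Z$ acts trivially. The groups $H_a(X;K)=\Lambda^aX_K$ and $H_b(Z;K)=\Lambda^bZ_K$ have weights $a$ and $2b$. Filtering $W$ by the powers of the augmentation ideal of $N$ shows that all these homology groups decompose by weight, and that
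\begin{equation}\label{pos}
\text{if all weights of $W$ exceed $L$, then so do all weights of its homology.}
\end{equation}

\begin{lm}\label{koszul}
Let $(Y,\nu)$ be $(X,1)$ or $(Z,2)$. Let $W$ be the quotient, by its part of weight greater than $L$, of a free $\Sym(\n_\nu)$-module graded in weights $\geq0$. Let $Y$ act by exponentials. In weights at most $L$, the map
$$H_b(Y;W)\to H_b(Y;W_Y)=\Lambda^bY_K\otimes W_Y$$
is injective, with image $\Lambda^bI_\nu\otimes W_Y$.
\end{lm}

\begin{proof}
Filter $W$ by weight. The first page of the resulting spectral sequence consists of the spaces $\Lambda^bY_K\otimes W_i$, of weight $\nu b+i$. A differential lowers $b$ by one and preserves the weight, so it raises $i$ by exactly $\nu$. Thus only one page has a non-zero differential, and it is the Koszul differential of $Y_K\to\n_\nu$.

In weights at most $L$, the truncation does not affect this complex. Choose a linear splitting $Y_K\simeq I_\nu\oplus\n_\nu$. The complex is then the tensor product of $\Lambda^*I_\nu$ with the Koszul complex of a free $\Sym(\n_\nu)$-module. So its homology is $\Lambda^*I_\nu\otimes W_Y$, and comparison with the spectral sequence for $W_Y$ finishes the proof.
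\end{proof}

\subsection{The criterion}
Let $F$ be a pure tensor functor of degree $r$. The element $\tau(2)$ grades $F_n$ by weights $w$ with $|w|\leq r$. A tensor of weight $w$ has at least $|w|$ of its factors in the last summand of $H^n$. So the weight space $F_{n,w}$ is the value on $H^{n-1}$ of a tensor functor of degree $\leq r-|w|$.

\begin{pr}\label{crit}
Let $V$ and $h$ be as in Lemma~\ref{wts}, and let $u\in\Z$. Suppose that
\begin{equation}\label{terms}
H_{d-a-b}\big(\Gamma_{n-1};\,F_{n,w}\otimes\Lambda^aI_1\otimes\Lambda^bI_2\otimes V_{-h}\big)=0
\end{equation}
whenever $a,b\geq0$ and $w+a+2b=u+h$. Then the map
$$H_d(\Gamma_{n-1};(F_n\otimes V)_u)\to H_d(\Gamma_n;F_n\otimes V)$$
is zero. The same holds for the opposite subgroup $N^-$, after negating all gradings and replacing $h$ by $h'$.
\end{pr}

\begin{proof}
Choose $L\geq\max(h+h',\,u+h+r)$. Let $U$ be the quotient of $U(\n)$ by its part of weight greater than $L$. The group $\exp\n$ acts on $U$ by left multiplication, and $\G_{n-1}$ acts by conjugation. By Lemma~\ref{wts}, multiplication is a surjection of graded $B$-modules
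$$U\otimes V_{-h}\to V .$$
Since $\G_{n-1}$ is reductive, it has a graded $\G_{n-1}$-equivariant section. Hence our map factors through $H_d(B;F_n\otimes U\otimes V_{-h})$, and lands there in the part of weight $u$. We show that this part is zero.

Filter $F_n$ by the $B$-submodules $\bigoplus_{w'\geq w}F_{n,w'}$. The group $N$ acts trivially on the quotients. So it is enough to treat $F_{n,w}\otimes U\otimes V_{-h}$, where $N$ acts on $U$ alone. The two outer factors contribute the weight $w-h$. We are therefore concerned with the weight $u+h-w\leq L$ in the homology of $N$ with coefficients in $U$.

Consider the Hochschild--Serre spectral sequence of $Z\subset B$. The algebra $U(\n)$ is free over $\Sym(\n_2)$, with quotient $\Sym(\n_1)$. By Lemma~\ref{koszul}, there is a $B/Z$-equivariant surjection from $H_b(Z;U)$ onto the truncation of $\Lambda^bI_2\otimes\Sym(\n_1)$ in weights at most $L$. Its kernel has weights greater than $L$, so by \eqref{pos} it can be ignored.

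Now consider the spectral sequence of $X\subset B/Z$ with these new coefficients. By Lemma~\ref{koszul} again, their $a$-th homology under $X$ is $\Lambda^aI_1\otimes\Lambda^bI_2$ in weights at most $L$. This space has weight $a+2b$. So the terms of total degree $d$ and weight $u$ are exactly the groups \eqref{terms}, which vanish.

The argument for $N^-$ is the same, with $\tau$ replaced by $\tau^{-1}$.
\end{proof}

\section{Homology with arbitrary algebraic coefficients}\label{smain}

For $m\geq0$, let $(\mathrm{V}_m)$ be the following assertion.
\begin{quote}
If $2d+r=m$ and $n\geq 2m+s+3$, then $H_d(\Gamma_n;F_n\otimes V)=0$ for every tensor functor $F$ of degree $\leq r$ and every irreducible representation $V$ of $\G_n$ of degree greater than $m$.
\end{quote}
The next two lemmas are proved under the following hypothesis.

\begin{hyp}\label{ind}
The assertion $(\mathrm{V}_{m'})$ holds for all $m'<m$. We have $2d+r=m$ and $n\geq 2m+s+3$. The functor $F$ is a pure tensor functor of degree at most $r$, and $V$ is an irreducible representation of $\G_n$.
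\end{hyp}

\begin{lm}\label{onto}
The map $H_d(\Gamma_{n-1};F_{n-1}\otimes V)\to H_d(\Gamma_n;F_n\otimes V)$ is surjective.
\end{lm}

\begin{proof}
The cokernel is $E^2_{0,d}$ in the spectral sequence of \S\,\ref{ssss}, whose abutment vanishes in total degree $d$. So it suffices to show, for each $q<d$, that the row $\tilde E^1_{\bullet,q}$ is exact in column $d-q+1$. Put
$$p_0=d-q+2,\qquad m_0=2q+r<m .$$
Only the columns $p\leq p_0$ are involved. Since $m=m_0+2(d-q)$ and $s\geq3$, we have
$$n-p_0\geq 2m_0+s+3\qquad\text{and}\qquad n\geq 2m_0+3p_0 .$$
The first inequality shows that \eqref{E1} and $(\mathrm{V}_{m_0})$ apply in these columns. Hence only the constituents of degree at most $m_0$ of the restriction of $V$ to $\G_{n-p}$ contribute to $\tilde E^1_{p,q}$. If there are none for any $p\leq p_0$, the row is zero in these columns.

Otherwise, by Lemma~\ref{rows}, $V=V_\lambda(n)\otimes\chi$ with $\lambda$ admissible in rank $n-p_0$. The filtration $\Phi^p$ splits $\G_{n-p}$-equivariantly, so it induces a finite filtration of $\tilde E^1_{p,q}$ whose quotients are the homology groups of the quotients of $\Phi^p$. By Lemma~\ref{filt}, the faces respect these filtrations. The associated graded complex is the sum over $\mu$ of the complexes
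$$p\longmapsto H_q\big(\Gamma_{n-p};F_{n-p}\otimes V_\mu(n-p)\otimes\chi\big)\otimes\Sch_{\lambda/\mu}(H^p).$$
Here $d_i$ is stabilization on the first factor, and omits the $i$-th summand of $H^p$ in the second.

If $|\mu|>m_0$, the first factor is zero for all $p\leq p_0$, by $(\mathrm{V}_{m_0})$. If $|\mu|\leq m_0$, then $2q+r+|\mu|\leq2m_0$, so the stabilization maps are bijective by Corollary~\ref{stab2}. In that case the complex is a fixed vector space tensored with the complex $p\mapsto\Sch_{\lambda/\mu}(H^p)$.

This last complex is contractible. Indeed, the inclusion $\iota:H^p\to H\oplus H^p$ satisfies $d_1\iota=\mathrm{id}$ and $d_{i+1}\iota=\iota d_i$. So the row is exact in every column $p<p_0$.
\end{proof}

\begin{lm}\label{zero}
If $V$ has degree $k>m$, the map $H_d(\Gamma_{n-1};F_n\otimes V)\to H_d(\Gamma_n;F_n\otimes V)$ is zero.
\end{lm}

\begin{proof}
We treat each weight space $(F_n\otimes V)_u$ separately. Suppose first that $u\geq0$ and $u+h\geq1$. We check the hypothesis of Proposition~\ref{crit}.

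Let $w+a+2b=u+h$, with $F_{n,w}\neq0$ and $d'=d-a-b\geq0$. The module $F_{n,w}\otimes\Lambda^aI_1\otimes\Lambda^bI_2$ is the value on $H^{n-1}$ of a tensor functor of degree $\leq r'=r-|w|+a$. We have
$$m':=2d'+r'=m-(|w|+a+2b)\leq m-(u+h)\leq m-\max(h,1).$$
In particular $m'<m$ and $n-1\geq 2m'+s+3$. Moreover $k-h>m-h\geq m'$ and $n/2-1>m'$. By Lemma~\ref{wts}, every constituent of $V_{-h}$ has degree greater than $m'$. So \eqref{terms} follows from $(\mathrm{V}_{m'})$.

The opposite subgroup deals in the same way with the weights $u\leq0$ such that $h'-u\geq1$. These two cases cover every $u$, including $u=0$, because $h+h'\geq1$.
\end{proof}

\begin{thm}\label{main}
Let $F$ be a tensor functor of degree $\leq r$, and let $V$ be an irreducible representation of $\G_n$ of degree greater than $2d+r$. If $n\geq 4d+2r+\rho+5$, then $H_d(\Gamma_n;F_n\otimes V)=0$.
\end{thm}

\begin{proof}
We prove $(\mathrm{V}_m)$ by strong induction on $m$. Homology commutes with direct sums, so we may assume that $F$ is pure. The surjection of Lemma~\ref{onto} factors through the zero map of Lemma~\ref{zero}, so its target is zero.
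\end{proof}

Theorem~\ref{t1} is the case $F=K$. We deduce twisted stability in a range independent of the representation.

\begin{cor}\label{unif}
Let $n\geq 4d+\rho+5$. For every $\lambda$ admissible in rank $n$ and every $\chi$, the map
$$H_d(\Gamma_n;V_\lambda(n)\otimes\chi)\to H_d(\Gamma_\infty;V_\lambda(\infty)\otimes\chi)$$
is an isomorphism. If $\chi$ is non-trivial on $\Gamma_\infty$, both groups are zero.
\end{cor}

\begin{proof}
If $|\lambda|\leq2d$, apply Corollary~\ref{stab2}. If $|\lambda|>2d$, the homology is zero in all ranks $\geq n$ by Theorem~\ref{main}.

Suppose that $\chi(g)\neq1$ for some $g\in\Gamma_l$, and let $g$ act on the last $l$ summands of $H^{n+l}$. It centralizes $\Gamma_n$ and acts on $V_\lambda(n)\otimes\chi$ by the scalar $\chi(g)$. Inner automorphisms act trivially on homology, so stabilization from rank $n$ to rank $n+l$ is zero.
\end{proof}

\section{The stable values}\label{sval}

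\subsection{Traceless tensors}
We use the main theorem of \cite{Dj} in the following form.

\begin{thm}[{\cite[Proposition 4.7 and Theorem 5.3]{Dj}}]\label{dj}
Let $F$ be a polynomial functor from $\PP(R)$ to $K$-vector spaces. There are isomorphisms
$$H_*(\Gamma_\infty;F_\infty)\simeq H_*(\Gamma_\infty;K)\otimes H_*(\Q;F),\qquad H_*(\Q;F)\simeq\Tor^{\PP(R)}_*(K[T],F).$$
The first is natural for transformations between such functors that are defined on $\Q$.
\end{thm}

Put $\Hh=\Tor_*^{R_K}(\bar S,S)$, and let $\Hh_+$ be its part of positive degree. The next proposition is the analogue over $K$ of \cite[Corollary 5.9]{Dj}. It does not require $2$ to be invertible in $R$.

\begin{pr}\label{match}
We have $H_*(\Q;E\otimes E)\simeq\Hh$. The external coproducts give an isomorphism
$$H_*(\Q;E^{\otimes k})\simeq\bigoplus_\pi\ \bigotimes_{\{a,b\}\in\pi}\Hh ,$$
where $\pi$ runs over the perfect matchings of $\{1,\dots,k\}$. The contraction $c_{ab}$ is zero on the summands with $\{a,b\}\notin\pi$. On the others it is the projection $\Hh\to\Hh_0$ in the factor $\{a,b\}$.
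\end{pr}

\begin{proof}
By the adjunction \eqref{adj}, we must compute Tor over $\PP(R)^k$ between the functors $K[T(P_1\oplus\dots\oplus P_k)]$ and $E(P_1)\otimes\dots\otimes E(P_k)$. Writing $P^\vee$ for the dual of $P$, we have
$$K[T(P_1\oplus\dots\oplus P_k)]=\bigotimes_aK[T(P_a)]\otimes\bigotimes_{a<b}K[\Hom(P_a,P_b^\vee)].$$
Split each factor into $K$ and its augmentation ideal. The summands are indexed by the graphs on $\{1,\dots,k\}$, loops being allowed. Computing Tor first in the variable $P_a$, we find that a graph contributes nothing in each of the following cases.
\begin{itemize}
\item The vertex $a$ is isolated. Then the functor is constant in $P_a$, and $E(0)=0$.
\item At least two edges or loops meet $a$. Then Lemma~\ref{pira} applies.
\item Only a loop meets $a$. Then $-1\in\operatorname{Aut}(P_a)$ acts trivially on $K[T(P_a)]$ and by $-1$ on $E(P_a)$.
\end{itemize}
Only perfect matchings remain. The functor $K[\Hom(-,P^\vee)]$ is representable and $E(P^\vee)=\Hom_R(P,\bar S)$. So each edge contributes $\Tor_*^{\PP(R)}(\Hom_R(-,\bar S),E)$, which is $\Hh$ by Lemma~\ref{addtor}. The K\"unneth formula gives the decomposition.

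The projection onto the summand $\pi$ is obtained by restricting forms to the submodules $P_a\oplus P_b$ with $\{a,b\}\in\pi$. Under the adjunction, this is the external coproduct defined by the diagonal of $\Q$.

Finally, $\Q$ has an initial object, so constant functors have homology only in degree zero. By \eqref{contr}, $c$ thus induces the projection $\Hh\to\Hh_0$. The formula for $c_{ab}$ follows from the naturality of coproducts.
\end{proof}

Exchanging the factors of $E\otimes E$ defines an action of $\Sy_2$ on $\Hh$. For even $k$, put
$$M_k=\bigoplus_\pi\ \bigotimes_{\{a,b\}\in\pi}\Hh_+=\operatorname{Ind}_{\Sy_2\wr\Sy_{k/2}}^{\Sy_k}\big(\Hh_+^{\otimes k/2}\big),$$
and put $M_k=0$ for odd $k$. The projections of $S$ onto the $S_j$ act on both arguments of $\Hh$. We can therefore define
$$M_\lambda=e_\lambda M_{|\lambda|}.$$

\begin{proof}[Proof of Theorem~\ref{t2}]
By Corollary~\ref{unif}, it remains to compute $H_*(\Gamma_\infty;V_\lambda(\infty))$. Formula \eqref{kernel} passes to the colimit. By Theorem~\ref{dj} and Proposition~\ref{match}, the common kernel of the contractions on $H_*(\Gamma_\infty;E_\infty^{\otimes k})$ is $H_*(\Gamma_\infty;K)\otimes M_k$. Now apply $e_\lambda$.
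\end{proof}

\subsection{Examples of calculations}
\begin{proof}[Proof of Theorem~\ref{t4}]
The algebra $R_K$ is semisimple, so $\Hh_+=0$. Hence $M_\lambda=0$ whenever $|\lambda|>0$, and Theorem~\ref{t2} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Here $E$ is the sum of the standard representation and its dual. An edge contributes only if it joins a standard factor to a dual factor. It then contributes the positive part of $\Tor_*^{A_K}(K,K)$, which is $\Omega^+$ by the Hochschild--Kostant--Rosenberg theorem.

So the part of $M_k$ with $j$ standard and $j'$ dual factors, in fixed positions, is zero if $j\neq j'$. If $j=j'$, it is induced from the representation $(\Omega^+)^{\otimes j}$ of the diagonal subgroup of $\Sy_j\times\Sy_j$. Frobenius reciprocity gives the formula.
\end{proof}

\begin{ex}\label{exsharp}
In Theorem~\ref{t3}, take $\alpha=(d)$ and $\beta=(1^d)$. For $n\geq4d+\rho+5$ we get
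$$H_d(GL_n(A);V_{\alpha,\beta})\simeq\Sym^d(\Omega^1_{A/\Z}\otimes_AK).$$
This is non-zero for $A=\Z[x]$ or $A=\mathbb{C}$. The representation has degree $2d$, so the bound on the degree in Theorem~\ref{t1} cannot be lowered.
\end{ex}

\begin{ex}
For $A=\Z[x_1,\dots,x_t]$, homotopy invariance of $K$-theory and \cite{Bo1} show that $H_*(GL_\infty(A);K)$ is an exterior algebra on classes of degrees $5,9,13,\dots$. Also $\Omega^+=\Lambda^{>0}(K^t)$. Theorem~\ref{t3} thus gives the dimensions of all the twisted homology groups in its range.
\end{ex}

\begin{rem}
Let $\Bbbk$ be a field of characteristic zero, so that $\rho=1$. By Borel and Tits \cite[Th\'eor\`eme 10.3]{BT}, every irreducible finite-dimensional representation of the abstract group $Sp_{2n}(\Bbbk)$ over $K$ is a tensor product of algebraic representations taken through distinct embeddings $\Bbbk\to K$. So for $n\geq4d+6$, Theorem~\ref{t2} computes $H_d(Sp_{2n}(\Bbbk);V)$ for \emph{every} irreducible finite-dimensional representation $V$ over $K$, in terms of $H_*(Sp_\infty(\Bbbk);K)$ and of K\"ahler differentials. This applies in particular to the Lie groups $Sp_{2n}(\mathbb{R})$ and $Sp_{2n}(\mathbb{C})$ made discrete.
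\end{rem}

\appendix
\section{Functor homology}

All functors here take values in $K$-vector spaces. A functor is \emph{reduced} if it vanishes at $0$. We refer to \cite{Pi} and to the appendix of \cite{Dj} for background. The direct sum $\oplus:\PP(R)^k\to\PP(R)$ and the diagonal are adjoint on both sides. Hence, for $X$ contravariant and $F_1,\dots,F_k$ covariant,
\begin{equation}\label{adj}
\Tor_*^{\PP(R)}(X,F_1\otimes\dots\otimes F_k)\simeq\Tor_*^{\PP(R)^k}(X\circ\oplus,F_1\boxtimes\dots\boxtimes F_k),
\end{equation}
and likewise with the variances exchanged. The two lemmas below are classical, and the first is due to Pirashvili.

\begin{lm}\label{pira}
All Tor groups between an additive functor and a tensor product of two reduced functors are zero.
\end{lm}

\begin{proof}
Apply \eqref{adj} with $k=2$. An additive functor composed with $\oplus$ is a sum of two functors, each constant in one variable. Tor between a constant functor and a reduced functor is zero, since $0$ is a zero object. The K\"unneth formula concludes.
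\end{proof}

\begin{lm}\label{addtor}
For a right $R_K$-module $M$ and a left $R_K$-module $M'$, we have
$$\Tor_*^{\PP(R)}\big(\Hom_R(-,M),\,-\otimes_RM'\big)\simeq\Tor_*^{R_K}(M,M').$$
\end{lm}

\begin{proof}
Resolving $M'$ by free modules, it suffices to show that for $M'=R_K$ the left side is $M$, concentrated in degree zero. Let $\bar K[P]$ be the augmentation ideal of the group algebra of $P$. In degrees $i\geq1$, the normalized bar complex of the abelian group $P$ has terms $\bar K[P]^{\otimes i}$ and homology $\Lambda^i(P_K)$.

For $i\geq2$, Lemma~\ref{pira} applies to both functors, the second being a summand of $P_K^{\otimes i}$. The two hyperhomology spectral sequences then show that $P\mapsto P_K$ and $P\mapsto\bar K[P]$ have the same Tor groups with $\Hom_R(-,M)$. The latter functor is the reduced summand of the projective functor $K[\Hom_R(R,-)]$, so these groups reduce to $\Hom_R(R,M)=M$ in degree zero.
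\end{proof}

\end{document}
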